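\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\eps{\varepsilon}
\def\cO{\mathcal O}
\def\cN{\mathcal N}
\def\cT{\mathcal T}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\inte}{int}

\title{Origami Hypersurfaces in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a closed $n$-manifold which embeds smoothly in $\R^{n+1}$. We prove that every polyhedral metric on $M$, however singular, is realized by an embedded polyhedral hypersurface in $\R^{n+1}$, and that such realizations approximate every strictly short embedding. This extends the theorem of Burago and Zalgaller from surfaces to all dimensions.
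\end{abstract}

\section{Introduction}

\subsection{Context and Main Results}

A {\it Euclidean polyhedron\/} is a finite simplicial complex made of Euclidean simplices glued by isometries. A continuous map from such a space into $\R^N$ is a {\it piecewise isometry\/} if it is affine and distance preserving on each simplex of some subdivision. These affine maps are its {\it pieces\/}. An {\it origami embedding\/} is an injective piecewise isometry.

A {\it polyhedral structure\/} on a closed smooth $n$-manifold $M$ is a Euclidean polyhedron $P$ with a homeomorphism $\phi:P\to M$ that is smooth and nonsingular on each closed simplex. We call $\phi$ a {\it smoothing\/}. Whitehead [{\bf W}] showed that every $M$ has such a triangulation. We put no condition on the shapes of the simplices, so the cone angles are arbitrary.

Burago and Zalgaller [{\bf BZ1}], [{\bf BZ2}] proved that every closed orientable polyhedral surface has an origami embedding in $\R^3$. This is the polyhedral counterpart, for surfaces, of the $C^1$ embedding theorem of Nash [{\bf N}] and Kuiper [{\bf Ku}]. For flat tori the picture is now very precise. Lazarus and Tallerie [{\bf LT}] found one triangulation that realizes all of them. Schwartz [{\bf Sc}] proved that the least number of vertices of an origami torus is $8$. Doyle, Lander, Schwartz and Trettel [{\bf DLST}] realized every flat torus on a single $8$-vertex triangulation.

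In higher dimensions even existence was in doubt. If injectivity is dropped, then every $n$-dimensional Euclidean polyhedron has a piecewise isometry into $\R^n$. This is due to Zalgaller [{\bf Z}] in low dimensions and to Krat [{\bf Kr}] in general, and Akopyan [{\bf A}] proved an approximation version. For embeddings, the best published general result known to us is Minemyer's [{\bf M}], with target $\R^{3n}$. Saucan [{\bf Sa}] explains why the construction of Burago and Zalgaller does not carry over to $n\geq 3$. We show that their theorem does.

\begin{theorem}\label{one}
If a closed smooth $n$-manifold $M$ embeds smoothly in $\R^{n+1}$, then every polyhedral structure on $M$ has an origami embedding in $\R^{n+1}$.
\end{theorem}

In particular, any gluing of Euclidean simplices which is PL homeomorphic to the standard $n$-sphere can be folded into an embedded hypersurface of $\R^{n+1}$.

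Call a map on $P$ {\it short\/} if it is smooth on each closed simplex and its derivative has norm at most $1$ there, and {\it strictly short\/} if the norm is less than $1$. Any smooth embedding of $M$ becomes strictly short after scaling. Hence Theorem \ref{one} follows from a polyhedral Nash--Kuiper theorem.

\begin{theorem}\label{two}
Let $\phi:P\to M$ be a polyhedral structure on a closed orientable $n$-manifold, and let $f:M\to\R^{n+1}$ be a smooth immersion such that $f\circ\phi$ is strictly short. Then $f\circ\phi$ is a uniform limit of locally injective piecewise isometries. If $f$ is an embedding, these can be taken to be origami embeddings.
\end{theorem}

The result also applies to polyhedra that are not manifolds.

\begin{corollary}
A Euclidean polyhedron $X$ which embeds piecewise linearly in $\R^n$ has an origami embedding in $\R^{n+1}$.
\end{corollary}

\begin{proof}
After subdivision, $X$ is a full subcomplex of a smooth triangulation of $S^n$. Give every edge outside $X$ the same length $\Lambda$. For large $\Lambda$ all the simplices are Euclidean. Apply Theorem \ref{one} and restrict to $X$.
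\end{proof}

\subsection{Folding the Ambient Space}

The first difficulty is exactness. Corrugation gives maps that are nearly isometric, but we need an exact isometry with finitely many pieces. We get exactness by folding the ambient space.

Suppose that a map between $(n+1)$-dimensional flat spaces is a very mild contraction along a field of hyperplanes and a definite contraction across them. Our Folding Lemma approximates it by a piecewise isometry whose pieces respect the hyperplane field up to a small error. Such a folding is far from injective. Even so, it does not damage a hypersurface whose pieces are all transverse to the normals of the hyperplanes. It lets us move an exact solution from one smooth hypersurface to another with almost the same metric.

\subsection{The Singular Set}

The second difficulty is that the singular set of $P$ can have dimension $n-2$, and it must be bent along with everything else. We add the open simplices one at a time, from the top dimension down.

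To add a simplex $S$, we find a second immersion of $M$ in which $S$ lies straight and at almost full length. By induction this immersion has an exact approximation outside a thin tube around $S$. Because $S$ is straight, we can fill in the tube with $\dim S+1$ folds. The Folding Lemma then carries the result back to the original immersion. Every piece stays transverse to a vector field, and injectivity follows at the very end from a degree count.

\subsection{Sources}

The operation of replacing part of a piecewise isometry by a cone, and its use to match finitely many points, come from Brehm's proof of his extension theorem [{\bf Br}]. The corrugations are those of Nash and Kuiper, in Gromov's form [{\bf G}]. The Immersion Lemma below is a routine piece of convex integration, included for completeness. The scaling in \S\ref{folding} is that of von K\'arm\'an plate theory, and the Net Lemma uses a device of Minty [{\bf Mi}]. Beyond standard differential topology, the proof quotes two results: the existence of some piecewise isometry from $P$ to a Euclidean space, and the Loop Lemma stated in \S\ref{loops}.

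\section{Proof of Theorem \ref{two}}

Orient $M$, and orient $P$ by $\phi$. Let $g$ be the metric of $P$ and $e$ the Euclidean metric. Statements about derivatives on $P$ are meant on each closed $n$-simplex. By [{\bf Kr}] or [{\bf M}] there is a piecewise isometry $Z$ from $P$ to a Euclidean space. Subdivide $P$, once and for all, so that $Z$ is isometric on each simplex.

\subsection{The Main Lemma}

\begin{lemma}[Degree]
Suppose $h:P\to M$ is homotopic to $\phi$ and is smooth, with positive Jacobian, on each closed $n$-simplex of some subdivision. Then $h$ is a homeomorphism.
\end{lemma}

\begin{proof}
The degree is one, so $h$ is onto and a generic point has exactly one preimage. All fibers are finite. The local degree at any point is positive, since it counts the nearby preimages of nearby generic values, and some of these values are attained. Two points with the same image would therefore give a generic point with two preimages.
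\end{proof}

Let $T$ be a linear map from the tangent space of an $n$-simplex to $\R^{n+1}$. For a vector $v$ put $[T,v]=\det(Te_1,\dots,Te_n,v)$, where $e_1,\dots,e_n$ is a positive orthonormal basis.

A {\it $J$-model\/} is a triple $(\phi,f,L)$ consisting of an orientation preserving smoothing, a smooth immersion $f:M\to\R^{n+1}$, and a smooth map $L:M\to S^n$, such that $F=f\circ\phi$ is strictly short and $[dF,L]\geq J$. Here we write $L$ also for $L\circ\phi$. The singular values of $dF$ then lie in $[J,1]$.

A {\it control\/} for the model is a finite list $\Xi=(\xi_1,\dots,\xi_N)$ of continuous vector fields on $P$, each tangent to every simplex, such that
$$|\Xi t|^2-|dF\,\Xi t|^2\leq |t|^2,\qquad \Xi t=\textstyle\sum t_j\xi_j,\qquad t\in\R^N.$$
A very long field can belong to a control, provided that $F$ nearly preserves its length.

A {\it $(b,C)$-approximation\/} of accuracy $\eps$ on a compact set $K$ is a piecewise isometry $G$, defined near $K$, with
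$$|G-F|<\eps,\qquad [dG,L]\geq b,\qquad \|dG\,\Xi-dF\,\Xi\|\leq C.$$
List the open simplices $S_1,S_2,\dots$ of $P$ in order of nonincreasing dimension. The sets $U_i=S_1\cup\dots\cup S_i$ are open.

\begin{lemma}[Main]
For each $i$ and each $J>0$ there are $b,C>0$ such that every $J$-model, with any control, has $(b,C)$-approximations of every accuracy on every compact subset of $U_i$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{two}]
Take $K=P$, let $L$ be the positive unit normal of $f$, and use the empty control. A sufficiently accurate approximation lifts to the tubular neighborhood $M\times(-t_0,t_0)$ of $f$. Since $b$ does not depend on the accuracy, the projection of the lift to $M$ has positive Jacobian. By the Degree Lemma the lift is injective. The tubular neighborhood is immersed in $\R^{n+1}$, and it is embedded if $f$ is.
\end{proof}

\subsection{Four Tools}

We prove the Main Lemma modulo the following results. The first is proved in \S\ref{folding} and the others in \S\ref{rest}.

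\begin{lemma}[Folding]
Given $n$ and $\lambda\in(0,1)$, there are $C_*,\eps_*,s_*>0$ such that the following holds for $0<s<s_*$. Let $W$ be an $(n+1)$-manifold, made flat by an immersion in $\R^{n+1}$. Let $\Theta:W\to\R^{n+1}$, $\Gamma:W\to SO(n+1)$ and $L:W\to S^n$ be smooth. Let $\Sigma$ and $R$ be the linear maps which fix $L^\perp$ and multiply $L$ by $\lambda$ and by $-1$ respectively. Suppose
$$\|d\Theta-(1-s^2)\Sigma\Gamma\|\leq\eps_*s^2 .$$
Then on each compact set $\Theta$ is a uniform limit of piecewise isometries whose derivatives lie, at each point, within $C_*s$ of $\Gamma$ or of $R\Gamma$.
\end{lemma}

Near an open $k$-simplex $\sigma$ of $P$ we use coordinates $(x,c)$, with $x\in\sigma\subset\R^k$ and $c$ in the normal cone of $\sigma$. Thus $g=dx^2+dc^2$. We always write $r=|c|$.

\begin{lemma}[Filling]
Let $k<n$, and let $B\subset\inte B'$ be $k$-simplices in $\sigma$. Let
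$$E(x,c)=(x,a(c),\beta r)\in\R^k\times\R^{n-k}\times\R,$$
where $a$ is continuous and homogeneous of degree one, $|a(c)|=\theta r$, and $\theta,\beta>0$ satisfy $\theta^2+\beta^2=1$. For each small $d>0$ there is $\eps_1>0$ with this property. Suppose $G$ is a piecewise isometry on $B'\times\{2d/3\leq r\leq 3d/2\}$ and $G,\partial_xG,\partial_rG$ are within $\eps_1$ of $E,\partial_xE,\partial_rE$. Then there is a piecewise isometry $G'$ on $\inte B\times\{r\leq 3d/2\}$ such that:
\begin{enumerate}
\item $G'=G$ near $r=3d/2$.
\item $G'=(x,0,0)+O(d)$, and its middle component has length less than $2\theta d$.
\item Each derivative of $G'$ is a derivative of $G$ followed by at most $k+1$ reflections, each within $O(d)$ of the reflection in the last coordinate.
\end{enumerate}
The constants in $O(d)$ depend only on $B$ and $B'$.
\end{lemma}

\begin{lemma}[Corrugation]
Let $\gamma$ be a smooth metric on $M$, let $L:M\to S^n$ be smooth, and let $e'$ be a smooth family of inner products on $\R^{n+1}$, indexed by $M$, with $e\leq e'\leq 4e$. Let $f$ be an immersion with $f^*e'<\gamma$ and $\det(df,L)\geq J\,{\rm vol}_\gamma$. For each $\delta\in(0,1)$, $f$ is a uniform limit of smooth immersions $f_1$ such that
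$$(1-\delta)\gamma<f_1^*e'<\gamma,\qquad \det(df_1,L)\geq c_n\det(df,L),$$
$$|df_1v-df\,v|^2\leq C_0\,(\gamma-f^*e')(v)\quad\mbox{for all }v\in TM.$$
Here $c_n>0$ depends only on $n$, and $C_0$ only on $n$ and $J$. We can keep $f_1=f$ near a given closed set on which $(1-\delta)\gamma<f^*e'$.
\end{lemma}

\begin{lemma}[Immersion]
Suppose $M$ immerses in $\R^{n+1}$. Let $\pi:M\to\R^{n+1}$ be a smooth map with $\pi^*e<\gamma$, which is an immersion on a contractible neighborhood of a compact set $X$. Then there is an immersion $f$ with $f^*e<\gamma$ which equals $\pi$ near $X$.
\end{lemma}

\subsection{Changing a Map near a Simplex}

Let $H$ be a vector valued map which is smooth on each simplex near $\sigma$. Let $A_t(x,c)$, for $0\le t\le 1$, be a smooth path of maps that are homogeneous of degree one in $c$, starting from the $c$-derivative of $H$ at $(x,0)$. Given cutoff functions $\chi(x)$ and $\tau(r)$, with $\chi$ compactly supported in $\sigma$, put
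$$H'=H+A_t-A_0,\qquad t=\chi(x)\tau(r).$$
Suppose $\tau$ is supported in $[0,r_0]$ and $|r\tau'|\leq r_0$. Then, in the support of the change, $dH'$ is within $O(r_0)$ of the linear map
$$(\dot x,\dot c)\mapsto \partial_xH(x,0)\,\dot x+\partial_cA_t\,\dot c .$$
We call these linear maps the {\it jets\/} of the path, and we call the operation {\it insertion\/}. For small $r_0$, any strict inequality satisfied by $dH$ and by all the jets is satisfied by $dH'$.

Since $\int dr/r$ diverges, we may take $\tau=1$ near $0$. We do this only when the $A_t$ are linear on each simplex, so that $H'$ stays smooth on each simplex. We may instead take $\tau=0$ near $0$ and $\tau=1$ on $[d/4,4d]$, for any small enough $d$. For maps into $M$ we work in a chart. If the jets have positive Jacobian, then a smoothing remains a smoothing, by the Degree Lemma.

Near $\sigma$ the fields of a control are nearly tangent to $\sigma$. So an insertion changes $H$ and $dH\,\Xi$ by as little as we like. We call a change of a model {\it negligible\/} if it has this property for $F$. After negligible changes we still have
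\begin{equation}\label{control}
|\Xi t|^2-|dF\,\Xi t|^2\leq 2|t|^2 .
\end{equation}

\subsection{Preparing the Model}

The Main Lemma is vacuous for $U_0=\emptyset$. Assume it for $U_{i-1}$. Put $S=S_i$ and $k=\dim S$. Fix a $J$-model $(\phi,f,L)$, a control $\Xi$, a compact set $K\subset U_i$, and an accuracy $\eps$.

A positive constant is {\it uniform\/} if it depends only on $P$, $i$ and $J$. Two small uniform constants, $\kappa$ and $\eta_0$, will be fixed along the way. The uniform constants in terms of which we fix them do not depend on them. After these come the nonuniform parameters
$$d,\quad \eta,\quad 1-\lambda,\quad s,\quad \delta,\quad \eps_2,$$
in this order. Each is small in terms of everything chosen before it.

\medskip\noindent{\bf Adjusting the vector field.}
We will later reflect pieces in a hyperplane, and this must not move $dF\,\Xi$ too much. Put $Y=dF\,\Xi$, a continuous field of linear maps on $P$. At each point let $t$ minimize $|L-Yt|^2+\kappa^{-2}|t|^2$, and put $m=L-Yt$. Comparison with $t=0$ gives $|m|\leq1$ and $|t|\leq\kappa$. The condition for a minimum is $Y^{\top}m=\kappa^{-2}t$, so $m\cdot Yt\geq0$. Also $[dF,m]=[dF,L]\geq J$, so $|m|\geq J$. With $\alpha=|m|$ and $L_1=m/\alpha$ we get $[dF,L_1]\geq J$ and
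\begin{equation}\label{adjust}
L=\alpha L_1+Yt,\qquad J\leq\alpha\leq L\cdot L_1,\qquad |t|\leq\kappa,\qquad |Y^{\top}L_1|\leq \frac1{\kappa J}.
\end{equation}
Replace $L_1$ by a very close smooth unit field on $M$. The resulting errors in Equation \ref{adjust} are as small as we like, and we will not record them.

\medskip\noindent{\bf A normal form along $S$.}
The set $K\cap S$ is compact. Choose simplices $B,B'$ and a smooth proper function $q$ on $\R^k$, with positive definite Hessian, so that the sets $Q_j=\{q\leq j\}$ satisfy
$$K\cap S\subset \inte B,\qquad B\subset\inte B',\qquad B'\subset\inte Q_0,\qquad Q_4\subset S.$$
For $k=0$ all these sets are the point $S$. For $k=n$ there are no $c$ or $y$ coordinates below, and the statements about them should be ignored.

\begin{lemma}[Normal Form]
After negligible changes, $(\phi,f,L_1)$ is a $J_1$-model and $M$ has positive coordinates $(x,y)\in\R^k\times\R^{n-k}$ near $\phi(Q_3)$ such that:
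\begin{enumerate}
\item Along $Q_3\times\{0\}$ the vectors $\partial f/\partial y_j$ have length $1-\eta_0$. They are orthogonal to each other, to the $\partial f/\partial x_l$, and to $L_1$.
\item For $x\in Q_3$ and $r\leq10d$ we have $\phi(x,c)=(x,a(c))$, where $a$ is $\frac15$-Lipschitz and maps rays into rays. For $d/4\leq r\leq4d$ we have $|a(c)|=\theta r$.
\end{enumerate}
The constants $J_1$ and $\theta$ are uniform. We may take $d$ arbitrarily small without changing $f$ or the coordinates.
\end{lemma}

\begin{proof}
Choose tubular coordinates with $\phi(x,0)=(x,0)$ in which Item 1 holds except for orthogonality to $L_1$. In the normal space of $f(\phi(S))$, rotate the positive unit normal of $f$ along the shortest arc to the direction of the projection of $L_1$, carrying the vectors $\partial f/\partial y_j$ along. This path preserves the induced metric and does not decrease $\det(df,L_1)$. Inserting it into $f$, with $y$ in the role of $c$ and $\chi=1$ on $Q_4$, gives Item 1.

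Let $a_x(c)$ be the $y$-component of the $c$-derivative of $\phi$ at $(x,0)$. On each simplex $a_x$ is linear, with singular values between uniform bounds. Fix $x_0\in Q_0$ and a small uniform $\theta$. Move the $c$-derivative of $\phi$ linearly to $(0,\theta a_x)$, and then move it to $(0,\theta a_{x_0})$ by sliding $x$ along a segment to $x_0$. The corresponding jets of $F$ are strictly short. On the second part of the path this is because $\partial_x f$ and $\partial_y f$ are orthogonal, and on the first part it follows by convexity. Their determinants with $L_1$ have a uniform lower bound. Insert this path with $\chi=1$ on $Q_4$. A further $C^1$-small change removes the remainder $O(r^2)$, so that $\phi=(x,\theta a_{x_0}(c))$ over $Q_4$ for small $r$.

Finally insert the path $\big(0,\theta a_{x_0}(c)\,(r/|a_{x_0}(c)|)^t\big)$, with $\chi=1$ on $Q_3$ and supported in $Q_4$, and with $\tau=0$ near $0$ and $\tau=1$ on $[d/4,4d]$. If $\theta$ is small these maps are $\frac16$-Lipschitz, and their Jacobians have a uniform lower bound. This gives Item 2.
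\end{proof}

\subsection{A Smooth Metric}

We next build a short map of $P$ that lays $B'$ out straight. Let $\pi_0:P\to\R^k$ be $Z$ followed by orthogonal projection to the affine span of $Z(S)$. It is short, and $\pi_0(x,c)=x$ near $S$.

Let $w={\rm id}-\nabla(\vartheta\circ q)$, where $\vartheta$ is a smooth convex function which is zero on $(-\infty,0]$ and has positive derivative on $(0,\infty)$. We take $\vartheta$ very small, and we choose it before $d$. Then, on the convex hull of $\pi_0(P)$, the map $w$ is short, equals the identity on $Q_0$, and is strictly short off $Q_0$. Also $|\partial_xf\,\dot x|<|dw\,\dot x|$ along $Q_3$ for $\dot x\ne0$.

Let $\chi(x)$ be a cutoff supported in $Q_3$ and equal to $1$ near $Q_2$. Let $\zeta(r)$ be a cutoff equal to $1$ for $r\leq6d$ and to $0$ for $r\geq10d$, with $|\zeta'|\leq1/(3d)$. Define
$$\Pi=(w\circ\pi_0,\ \chi\zeta a,\ 0):P\to\R^{n+1}.$$
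The map $\zeta a$ is $0.9$-Lipschitz and has size $O(d)$, and $w$ is strictly short on the support of $d\chi$. Hence $\Pi$ is short when $d$ is small. Put
$$\cN=Q_2\times\{r\leq5d\},\qquad \Pi_0(x,y)=(w(x),y,0).$$
Near $\cN$ we have $\Pi=\Pi_0\circ\phi$. For small $d$ and $\eta$, the set $K$ meets $\cN$ only over $\inte B$, and near $\phi(\cN)$ we have
\begin{equation}\label{zone}
f^*e<(1-\eta)^2\Pi_0^*e,\qquad (\Pi_0^*e-f^*e)(\partial/\partial y_j)\leq3\eta_0 .
\end{equation}

\begin{lemma}[Smooth Metric]
After a negligible change of $\phi$ away from $\cN$, the triple $(\phi,f,L_1)$ is a $J_2$-model with $J_2$ uniform, and there are a smooth metric $\gamma$ on $M$ and a Lipschitz map $\pi:M\to\R^{n+1}$ with
$$f^*e<\gamma,\qquad \phi^*\gamma<g,\qquad \pi^*e\leq\gamma\ \mbox{ almost everywhere}.$$
Near $\phi(\cN)$ we have $\pi=(1-\eta)\Pi_0$ and $\gamma=\pi^*e$.
\end{lemma}

\begin{proof}
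Start with the strictly short map $H=(1-\eta)\Pi$. Call $p\in P$ {\it good\/} if there is an inner product $\gamma$ on $T_{\phi(p)}M$ such that
\begin{equation}\label{good}
f^*e<\gamma,\qquad H^*e<\phi^*\gamma<g
\end{equation}
on every $n$-simplex containing $p$. These conditions are open, and they are convex in $\gamma$. Points of $\cN$ are good, by Equation \ref{zone}. Interior points of $n$-simplices are good: take $\gamma$ slightly less than $\phi_*g$.

We make the other open simplices $\sigma$ good, in order of increasing dimension, while keeping $F$ and $H$ strictly short. Suppose that we have a $J'$-model when we come to $\sigma$. The bad points of $\sigma$ form a compact set disjoint from $\cN$. Let $\chi$ be a cutoff equal to $1$ near this set, with support disjoint from $\cN$. Along the support choose a smooth family $\gamma_x$ which satisfies Equation \ref{good} wherever $\chi<1$, and which everywhere satisfies
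$$f^*e<\gamma_x\leq (J')^{-2}f^*e,\qquad H^*e<\phi^*\gamma_x<g\ \mbox{ on }T\sigma .$$
A partition of unity gives such a family. Indeed, these last conditions are convex, they follow from Equation \ref{good}, and they hold for a form slightly less than $\phi_*g$, computed on any one $n$-simplex containing $\sigma$.

Let $\nu(c)$ be the component of $\partial_c\phi(x,0)c$ that is $\gamma_x$-orthogonal to $\phi(\sigma)$. Its $\gamma_x$-length is at most $r/J'$. Move the $c$-derivative of $\phi$ linearly to $\frac12J'\nu$, and move that of $H$ linearly to $0$. Insert both paths, with the same $\chi$ and $\tau$. The final jets satisfy Equation \ref{good}. By convexity all jets of $F$ and $H$ are strictly short, and the Jacobian of $\phi$ drops by a factor of at most $(J'/2)^n$.

Where $\chi<1$ we must also check Equation \ref{good} for the jets at time $t$. The inequality $\phi^*\gamma_x<g$ holds by convexity. The new jet of $H$ at $(\dot x,\dot c)$ is the old one at $(\dot x,(1-t)\dot c)$. The same is true for $\phi$, except that we add $\frac12tJ'\nu(\dot c)$, which only lengthens the normal component. So $H^*e<\phi^*\gamma_x$ persists. Now all of $\sigma$ is good, and the simplices treated earlier have not been touched.

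When every point is good, put $\pi=H\circ\phi^{-1}$. Patch the local choices of $\gamma$ by a partition of unity, using $\pi^*e$ near $\phi(\cN)$.
\end{proof}

\subsection{Straightening the Simplex}

Let $\Sigma$ be the field of linear maps which fix $L_1^\perp$ and multiply $L_1$ by $\lambda$. Put $e'(v)=|\Sigma^{-1}v|^2$. If $\lambda$ is close to $1$ then $f^*e'<\gamma$. The Corrugation Lemma gives $f_1$, as close to $f$ as we like, with $(1-\delta)\gamma<f_1^*e'<\gamma$ and
\begin{equation}\label{nash}
|df_1v-df\,v|^2\leq C_0(\gamma-f^*e)(v).
\end{equation}
The constant $C_0$ is uniform, and $[d(f_1\circ\phi),L_1]$ has a uniform lower bound.

Next mollify $\pi$ away from $\phi(\cN)$, and multiply it by a constant slightly less than $1$. Apply the Immersion Lemma and then the Corrugation Lemma, with $e'=e$ and with the unit normal as $L$. We get an immersion $f_2$ with
$$(1-\delta)\gamma<f_2^*e<\gamma,\qquad f_2=(1-\eta')\Pi_0\ \mbox{ near }\phi(\cN),\qquad \eta<\eta'<2\eta .$$
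The bundle maps $df_2$ and $\Sigma^{-1}df_1$ induce almost the same metric. So there is a smooth $\Gamma:M\to SO(n+1)$ with
\begin{equation}\label{gamma}
\Gamma\,df_2=\Sigma^{-1}df_1+O(\delta),
\end{equation}
where the error is measured using $\gamma$ and its constant depends only on $n$. Put $L_2=\Gamma^{-1}L_1$. Then $(\phi,f_2,L_2)$ is a $J_3$-model, with $J_3$ uniform.

On $\phi(\cN)$ the map $f_2$ is horizontal, so the last coordinate of $L_2$ is at least $J_3$. By Item 1 of the Normal Form Lemma and Equations \ref{zone}, \ref{nash} and \ref{gamma},
\begin{equation}\label{tilt}
\mbox{the $y$-component of $L_2$ on $\phi(\cN)$ is at most a uniform multiple of }\sqrt{\eta_0}.
\end{equation}

Let $W=M\times(-t_0,t_0)$, made flat by the map $(p,t)\mapsto f_2(p)+tL_2(p)$. Put
$$\Theta(p,t)=(1-s^2)\big(f_1(p)+t\lambda L_1(p)\big).$$
By Equation \ref{gamma}, $d\Theta=(1-s^2)\Sigma\Gamma+O(\delta)$ along $t=0$. So the Folding Lemma applies once $\delta$ and then $t_0$ are small. It gives a piecewise isometry $\Psi$ near $M\times\{0\}$, as close to $\Theta$ as we like.

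\medskip\noindent{\bf A dent along $S$.}
Put $\beta=\sqrt{1-\theta^2}$. Choose a smooth function $h(r)$ with $0\leq h'\leq\beta$, which is constant for $r\leq d/4$, has slope $\beta$ on $[d/2,2d]$, and vanishes for $r\geq4d$. Since $|y|=\theta r$ wherever $h$ varies, $h$ is a smooth function of $y$. Let $\chi_1(x)$ be a cutoff supported in $Q_2$ and equal to $1$ on $Q_1$. Define $f_3$ by adding $(1-\eta')\chi_1h$ to the last coordinate of $f_2$ on $\phi(\cN)$. If $k=n$, put $f_3=f_2$. Write $F_j=f_j\circ\phi$.

The map $F_3$ is strictly short. To see this, note that $|da\,\dot c|^2+h'(r)^2\dot r^2\leq|\dot c|^2$, and that by convexity
$$(\chi_1h'\dot r+h\,d\chi_1\dot x)^2\leq h'^2\dot r^2+h^2\,\frac{(d\chi_1\dot x)^2}{1-\chi_1}\qquad\mbox{where }\chi_1<1 .$$
As $|d\chi_1|^2\leq{\rm const}\cdot(1-\chi_1)$, the last term is $O(d^2)|\dot x|^2$. It is supported where $w$ is strictly short, so it is absorbed for small $d$.

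The dent has slope at most $1/\theta$ in the $y$-directions and $O(d)$ in the $x$-directions. By Equation \ref{tilt}, $(\phi,f_3,L_2)$ is a $(J_3/2)$-model if $\eta_0$ is small enough. Let $b',C'$ be the constants that the induction hypothesis gives for $(J_3/2)$-models. They are uniform.

\subsection{Filling and Folding}

The dent only increases the induced metric, and $f_2^*e>(1-\delta)f^*e$. So $F_3$ satisfies Equation \ref{control} with $3$ in place of $2$. We enlarge $\Xi$ by the following fields.
\begin{itemize}
\item The fields $\eta^{-1/2}\partial/\partial x_l$, times a cutoff which is supported in $Q_0\times\{r\leq5d\}$ and equals $1$ on $B'\times\{r\leq9d/2\}$.
\item The field $\eta^{-1/2}\partial/\partial r$, times a cutoff which is supported in $Q_0\times\{d/2\leq r\leq2d\}$ and equals $1$ on $B'\times\{2d/3\leq r\leq3d/2\}$.
\end{itemize}
These are tangent to every simplex, and on their span $dF_3$ is $1-\eta'$ times an isometry. So one quarter of the enlarged list is a control for $F_3$.

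By induction there is a $(b',C')$-approximation $G_3$ to $F_3$, of accuracy $\eps_2$, on the compact set
$$\big(K\cup(B'\times\{r\leq5d\})\big)\setminus\big((\inte Q_0)\times\{r<d/2\}\big)\subset U_{i-1}.$$
Where the cutoffs equal $1$, the derivatives $\partial_xG_3$ and $\partial_rG_3$ are within $4C'\sqrt\eta$ of those of $F_3$. For small $\eta$ and $\eps_2$, the Filling Lemma applies to a vertical translate of $G_3$. We use it to extend $G_3$ over the tube $\cT=\inte B\times\{r\leq9d/2\}$, altering it only for $r<3d/2$.

Now flatten the dent. On $\cT$, compose the last coordinate with a zigzag function of slope $\pm1$ which takes values in $[-\eps_2,\eps_2]$ and is the identity on that interval. This changes nothing for $r\geq4d$. Call the result $G_2$. When $k=n$ we simply let $G_2=(x,0)$ on $\cT=\inte B$ and $G_2=G_3$ off $S$.

The map $G_2$ is a piecewise isometry defined near $K$. Outside $\cT$ it is within $\eps_2$ of $F_2$. On $\cT$ it is within $\eps_2$ of the horizontal region $F_2(\cN)$. So for small $\eps_2$ it lifts to the domain of $\Psi$ in $W$. Let $p'\in M$ be the first coordinate of the lift of $G_2(p)$. The distance from $p'$ to $\phi(p)$ is $O(d+\eta)$ on $\cT$, and elsewhere it tends to $0$ with $\eps_2$.

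\begin{lemma}\label{inner}
There are uniform constants $b_2,C_2$ such that each derivative $T_2$ of $G_2$ at a point $p$ satisfies
$$[T_2,L_2(p')]\geq b_2,\qquad \|T_2\,\Xi(p)-(dF_2\,\Xi)(\phi^{-1}p')\|\leq C_2 .$$
\end{lemma}

\begin{proof}
Outside $\cT$ this follows from the properties of $G_3$ and continuity. On $\cT$ it is immediate if $k=n$, so let $k<n$. Let $\mathbf z$ be the last basis vector. A derivative $T_3$ of $G_3$ has $[T_3,L_2]\geq b'$, and it sends each $\partial/\partial x_l$ to itself up to $O(\sqrt\eta)$. So the $x$-component of $L_2$ contributes only $O(\sqrt\eta)$ to this determinant. By Equation \ref{tilt}, we can fix $\eta_0$ so that the $y$-component contributes at most $J_3b'/100$. Hence $[T_3,\mathbf z]\geq b'/2$.

Reflection in the last coordinate does not change $[T_3,\mathbf z]$. By Item 3 of the Filling Lemma, $[T_2,\mathbf z]\geq b'/3$, and $T_2$ sends each $\partial/\partial x_l$ to itself up to $O(d+\sqrt\eta)$. Decomposing $L_2(p')$ in the same way gives $[T_2,L_2(p')]\geq J_3b'/4$.

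As $d$ and $\eta$ tend to $0$, both terms in the second inequality tend to $\Xi(x,0)$, regarded as a list of vectors in $\R^k\subset\R^{n+1}$.
\end{proof}

Our approximation is $G=\Psi\circ G_2$. It is a piecewise isometry near $K$, and $|G-F|<\eps$ if all the choices are small enough. Each derivative of $G$ is within $C_*s$ of $T$ or of $RT$, where $T=\Gamma(p')T_2$ and $R$ is the reflection in $L_1(p')^\perp$. Lemma \ref{inner} and Equations \ref{gamma}, \ref{nash} and \ref{control} give
$$[T,L_1]\geq b_2,\qquad \|T\,\Xi-Y\|\leq C_3,$$
with $C_3$ uniform. Here we use that $1-\lambda$ is small compared with the size of $\Xi$, that $p'$ is close to $\phi(p)$, and that the changes to the model were negligible.

It remains to return from $L_1$ to $L$, using Equation \ref{adjust}. Since $[T,T\,\Xi t]=0$, we have $|[T,Yt]|\leq C_3\kappa$. Therefore
\begin{align*}
[T,L]&=\alpha[T,L_1]+[T,Yt]\geq Jb_2-C_3\kappa,\\
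[RT,L]=-[T,RL]&=(2L\cdot L_1-\alpha)[T,L_1]-[T,Yt]\geq Jb_2-C_3\kappa .
\end{align*}
Also $\|RT\,\Xi-Y\|\leq C_3+2/(\kappa J)$. Neither $b_2$ nor $C_3$ depends on $\kappa$, so we can fix $\kappa=Jb_2/(2C_3)$. For small $s$ the map $G$ is a $(b,C)$-approximation, with the uniform constants
$$b=Jb_2/4,\qquad C=C_3+2/(\kappa J)+1.$$
This proves the Main Lemma, and with it Theorems \ref{one} and \ref{two}, modulo the four tools.

\section{Proof of the Folding Lemma}\label{folding}

The notation in this section is independent of the previous one. We first solve a local problem in the limit $s\to0$, by induction on the dimension. It is convenient to work with cones.

\subsection{Null Sections}

Let $V=\R^m\times\R$, with points $X=(x,z)$. On the space of vectors $Q=(x,z,v,u)\in V\times\R^m\times\R$, consider the form
$$\la Q,Q'\ra=x\cdot v'+x'\cdot v+uu'-zz'.$$
We say that $Q$ lies {\it over\/} $(x,z)$. A {\it section\/} assigns to each point a vector over it. It is {\it null\/} if its values satisfy $\la Q,Q\ra=0$. If $Q,Q'$ are null and lie over the same point, then
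\begin{equation}\label{same}
\la Q,Q'\ra=-\tfrac12(u-u')^2 .
\end{equation}
The two rays with $x=0$ are the {\it poles\/}. Over any other point, we can vary the $u$-coordinate of a null vector freely by adjusting $v$.

All sets below are cones, and all sections are positively homogeneous. Distances are measured over the unit sphere, and $\cO'\Subset\cO$ means that the closure of $\cO'$, minus the origin, lies in $\cO$. A {\it target\/} is a continuous null section $R$ on an open cone such that $\la R(X),R(Y)\ra>0$ whenever $X$ and $Y$ lie on different rays.

Let $\la\,,\ra_j$ be any sequence of symmetric forms converging to $\la\,,\ra$. A {\it folding\/} on an open cone $\cO$ is a sequence of continuous sections $G_j$, with finitely many convergent sequences $N_j$ of linear sections, called its {\it pieces\/}. We require that each $N_j$ be null for $\la\,,\ra_j$, and that $G_j$ agree at each point with one of the pieces. We pass to subsequences freely. So we may assume that $G_j$ converges locally uniformly to a piecewise linear null section $G$. The distance from the folding to $R$ means the distance from $G$ to $R$. None of the tolerances below depends on the forms, or on the number or size of the pieces.

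Foldings on all of $V$ exist. The linear sections $v=0$, $u=\pm z$ are null, and we can carry them over by linear maps that tend to the identity and take $\la\,,\ra$ to $\la\,,\ra_j$.

If the segment $XY$ lies in $\cO$, then
\begin{equation}\label{short}
\la G(X),G(Y)\ra\geq0 .
\end{equation}
Indeed, $\Delta=G(Y)-G(X)$ is a sum of null vectors over positive multiples of $Y-X$, so $\la\Delta,\Delta\ra\leq0$ by Equation \ref{same}.

\begin{lemma}[Net]
Let $R$ be a target, let $\cO'\Subset\cO$ lie in its domain, and let $\eps>0$. There is $\eps'>0$ such that a folding on $\cO$ which is within $\eps'$ of $R$ on an $\eps'$-dense set is within $\eps$ of $R$ on $\cO'$.
\end{lemma}

\begin{proof}
Suppose not, and take a sequence of counterexamples with bad points converging to $X$. Let $Q=(x,z,v,u)$ be the value at a bad point. By Equation \ref{short}, $\la Q,Q'\ra\geq0$ for a bounded set of vectors $Q'=(x',z',v',u')$ which approximates the graph of $R$ over a fixed ball about $X$. Since $2x\cdot v=z^2-u^2$, this gives
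$$(x-x')\cdot v+u^2/2\leq{\rm const}\cdot(1+|u|).$$
Choosing $x-x'$ of a definite length, and nearly in the direction of $v$, shows that $Q$ stays bounded.

In the limit we get a null vector $Q\neq R(X)$ over $X$ with $\la Q,R(Y)\ra\geq0$ for all $Y$ near $X$. Taking $Y=X$ gives $Q-R(X)=(0,0,v_0,0)$, and nullity gives $x\cdot v_0=0$. Now take $Y=X+t(\xi,0)$ with $t>0$, and put $\Delta=R(Y)-R(X)$. Then
$$0\leq\la Q,R(Y)\ra=t\,\xi\cdot v_0-\tfrac12\la\Delta,\Delta\ra\leq t\,\xi\cdot v_0+o(t),$$
by the continuity of $R$. As $\xi$ is arbitrary, $v_0=0$. This is a contradiction.
\end{proof}

\subsection{Brehm Moves}

Let $a$ be a point off the poles and $Q$ a null vector over $a$. Call $Q$ {\it generic\/} for a folding if its $u$-coordinate differs from that of $N(a)$ for each limit piece $N$. By adjusting $v$ we find $Q_j\to Q$ over $a$, null for $\la\,,\ra_j$. Put $\psi_j(X)=\la G_j(X),Q_j\ra_j$. By Equation \ref{same}, for large $j$ this function decreases in the direction $a$, at a rate bounded away from $0$. We call its zero set the {\it front\/}. For $X$ on the front, define
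$$G'_j(X+ta)=G_j(X)+tQ_j .$$
The pieces of $G_j'$ are
$$N_j(X)+\frac{\la N_j(X),Q_j\ra_j}{\la N_j(a),Q_j\ra_j}\,\big(Q_j-N_j(a)\big).$$
They are linear and null, and they converge because $Q$ is generic.

Suppose the folding is defined on all of $V$. Then each line parallel to $a$ meets the front once. The {\it Brehm move\/} replaces $G_j$ by $G_j'$ on $\{\psi_j<0\}$, which is a connected cone containing $a$. The new folding takes the value $Q$ at $a$.

\begin{lemma}[Fitting]
Let $a_1,\dots,a_l$ lie on distinct rays in the domain of a target $R$, off the poles. Any folding $G$ on $V$ can be altered so that its values at the $a_i$ are as close as we like to the $R(a_i)$. Suppose $\Sigma$ is a closed cone with $\la G(X),R(a_i)\ra>0$ for all nonzero $X\in\Sigma$ and all $i$. Then the alteration takes place in those components of $V\setminus\Sigma$ which contain some $a_i$.
\end{lemma}

\begin{proof}
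Make Brehm moves at $a_1,\dots,a_l$ in turn, using generic vectors very near the $R(a_i)$. These vectors pair positively with each other and with $G|_\Sigma$. So no move affects $\Sigma$ or an earlier $a_i$. Each move acts on a connected set containing its own $a_i$.
\end{proof}

By the Fitting and Net Lemmas, a target on $V\setminus\{0\}$ can be approximated by foldings when $m\geq1$. We need a relative version.

\subsection{Growth and Extension}

\begin{lemma}[Extension]
Let $R$ be a target on $V\setminus\{0\}$, let $\cO'\Subset\cO$ be open cones, and let $\eps>0$. There is $\eps'>0$ such that every folding on $\cO$ within $\eps'$ of $R$ agrees on $\cO'$ with a folding on $V$ within $\eps$ of $R$.
\end{lemma}

\begin{lemma}[Growth]
Let $R$ be a target, let $a$ be a point of its domain off the poles, and let $U$ be an open cone containing $a$. There is an open cone $U'\ni a$ with this property. For open cones $\cO'\Subset\cO$ in the domain of $R$ and for $\eps>0$, there is $\eps'>0$ such that every folding on $\cO$ within $\eps'$ of $R$ agrees on $\cO'\setminus U$ with a folding on $\cO'\cup U'$ within $\eps$ of $R$.
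\end{lemma}

We prove these together by induction on $m$. For $m=0$ the Extension Lemma is trivial, because $V$ consists of two rays and $R$ is one of the sections $u=\pm z$ on each.

\begin{proof}[Extension for $m-1$ implies Growth for $m$]
Shrink $U$ to a small convex cone whose closure lies in the domain of $R$. Choose a null vector $Q$ over $a$, with a different $u$-coordinate from $R(a)$, but so near $R(a)$ that $\psi=\la R,Q\ra$ is positive on $\partial U$. We have $\psi(a)<0$. If $X\notin\R a$, $t>0$ and $\Delta=R(X+ta)-R(X)$, then $\la\Delta,\Delta\ra<0$ and
$$0\leq\la\Delta-tQ,\Delta-tQ\ra=\la\Delta,\Delta\ra-2t\la\Delta,Q\ra .$$
So $\psi$ strictly decreases in the direction $a$. Let $\Omega\Subset U$ be the part of $U$ where $\psi<0$. Every line parallel to $a$, other than $\R a$, meets $\Sigma=\partial\Omega$ exactly once. Choose open cones $a\in U'\Subset U''\Subset\Omega$.

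We may assume that the coordinate $x_1$ of $a$ is nonzero. Let $V_1=\{x_1=0\}$. For a vector over $V_1$ that is orthogonal to $Q$, the coordinate $v_1$ is determined by the others. Dropping $x_1$ and $v_1$ identifies these vectors, and their form, with those for $m-1$. Define
\begin{equation}\label{link}
R_1(X-ta)=R(X)-tQ,\qquad X\in\Sigma,\quad X-ta\in V_1 .
\end{equation}
Since $R(X)$ is orthogonal to $Q$, pairings are preserved. So $R_1$ is a target on $V_1\setminus\{0\}$.

Choose $\cO'\Subset\cO_0\Subset\cO_1\Subset\cO_2\Subset\cO$. Let $G$ be a folding on $\cO$ within $\eps'$ of $R$. Move $Q$ by less than $\eps'$ to make it generic. If $\eps'$ is small, each line parallel to $a$ through $\Sigma\cap\cO_2$ meets the front at exactly one point near $\Sigma$. Use Equation \ref{link} with $G_j$, $Q_j$ and these front points. This gives a folding on the projection of $\Sigma\cap\cO_2$ to $V_1$, for the forms induced by $\la\,,\ra_j$ on the vectors orthogonal to $Q_j$. Its distance from $R_1$ tends to $0$ with $\eps'$.

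By induction we can extend this folding from the projection of $\Sigma\cap\cO_1$ to a folding $H^1$ on $V_1$ close to $R_1$. Put
$$H_j(Y+ta)=H^1_j(Y)+tQ_j .$$
This is a folding on $V$. It is close to $R$ on $\Sigma$, and it agrees with $G_j$ at the front points on the lines through $\Sigma\cap\cO_1$.

It remains to bring $H$ close to $R$ inside $\Omega$. Before choosing $\eps'$, fix a fine net $\{a_i\}$ in $\Omega\cap(\cO_0\cup U'')$, and then a thin closed collar $\Sigma'$ of $\Sigma$ which misses the net and $U''$. The pairings $\la R(X),R(a_i)\ra$ are positive for $X\in\Sigma$. So $\la H,R(a_i)\ra>0$ on $\Sigma'$, if the collar is thin and $\eps'$ is small. By the Fitting Lemma we can make $H$ nearly equal to $R$ on the net, without changing it on $\Sigma'$.

On $\cO_0\cup U''$, use $H$ on the inner side of the front and $G$ on the outer side. This is consistent, because the front lies in $\Sigma'$, and the points of $\cO_0$ in $\Sigma'$ lie on lines through $\Sigma\cap\cO_1$. The resulting folding is close to $R$ on the net and outside $\Omega\cup\Sigma'$. By the Net Lemma it is within $\eps$ of $R$ on $\cO'\cup U'$.
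\end{proof}

\begin{proof}[Growth for $m$ implies Extension for $m$]
Choose $\cO'\Subset\cO''\Subset\cO$. Add to $\cO''$ a small cone about each pole. If the pole lies in $\cO$, use the given folding there. Otherwise take the cone disjoint from $\cO''$, and use on it any folding of $V$ that is close to $R$.

Each remaining point $a$ has a neighborhood $U$ disjoint from $\cO'$. Finitely many of the corresponding cones $U'$ cover the remaining points. Apply the Growth Lemma to them in turn, shrinking the domain so little at each step that the final domain is $V\setminus\{0\}$. The tolerances are chosen from the last step back to the first.
\end{proof}

\subsection{Back to Euclidean Space}

Fix $\lambda\in(0,1)$. For small $s>0$, describe a map $G$ between subsets of $\R^n\times\R$ by the functions $(v,u)$ of $(x,z)$ defined by
$$G(x,sz)=(x+s^2v,\ su).$$
Let $R_0(x,z)=(-x,\lambda z)$. Say that a piecewise isometry has {\it complexity\/} at most $C$ if it has at most $C$ distinct pieces, and the coefficients of $(v,u)$ on each piece are at most $C$ in size. Let $B_t$ be the ball of radius $t$ about the origin in the $(x,z)$ coordinates.

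\begin{lemma}[Local]
There is $\rho\in(0,1)$ with the following property. For all $\eps,\mu>0$ there is $\eps'>0$, and for every $C$ there are $C',s_0>0$, such that this holds for $s<s_0$ and $K\subset B_2$. A piecewise isometry on the $\mu$-neighborhood of $K$, of complexity at most $C$ and within $\eps'$ of $R_0$, agrees on $K\setminus B_1$ with one on $K\cup B_\rho$, of complexity at most $C'$ and within $\eps$ of $R_0$.
\end{lemma}

\begin{proof}
Take $m=n+1$, with an extra coordinate $x_0$, and identify $(x,z)$-space with the slice $x_0=1$ of $V$. Use the forms
$$\la Q,Q'\ra_s=\la Q,Q'\ra+s^2\textstyle\sum_{i\geq1}v_iv_i' .$$
Given $(v,u)$ on the slice, define $v_0$ by requiring nullity. Then $2s^2v_0=|X|^2-|G(X)|^2$, where $X=(x,sz)$. This is affine when $G$ is an isometry. Conversely, for a vector with $x_0=0$, nullity says $|x+s^2v|^2+s^2u^2=|x|^2+s^2z^2$. So isometries correspond exactly to linear null sections. Hence a sequence of piecewise isometries with $s\to0$ and bounded complexity has a subsequence which is a folding, and foldings restrict to such sequences.

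The null section given by $R_0$ at $s=0$ is a target, because on the slice
$$\la R_0(X),R_0(X')\ra=|x-x'|^2+\tfrac12(1-\lambda^2)(z-z')^2 .$$
Apply the Growth Lemma with $a$ the origin of the slice and $U$ the cone over $B_1$. This gives $\rho$. Fix a finite cover of $B_2$ by balls of radius $\mu/4$. Let $\cO'$ be the cone over the union of those that meet $K$, and let $\cO$ be the cone over the union of their doubles. There are finitely many such pairs, so one $\eps'$ serves for all $K$. If $C'$ and $s_0$ did not exist, a sequence of counterexamples would give a folding that contradicts the Growth Lemma.
\end{proof}

\begin{proof}[Proof of the Folding Lemma]
Let $h>0$ be a scale, to be chosen after $s$. At $p\in W$ take rigid coordinates with origin $p$ and last axis $\Gamma(p)^{-1}L(p)$. In $\R^{n+1}$ take the origin $\Theta(p)$ and the images of these axes under $\Gamma(p)$. Measure lengths in units of $h$, and describe maps by $(v,u)$ as above. For small $h$, the map $\Theta$ is within $O(\eps_*+s)$ of $R_0$ on $B_{10}$. The descriptions at two points within $B_{10}$ of each other differ by a horizontal rotation, a translation of the variable, a bounded constant, and errors that tend to $0$ with $h$. So complexity, and distance from $\Theta$, change only by bounded factors when we change the center.

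Choose a maximal $(\rho/4)$-separated set of centers in the given compact set, for the Riemannian metric in which these $(x,z)$ coordinates are orthonormal at the center. Color the centers with $N$ colors so that centers of the same color are at least $20$ apart. For small $h$, the number $N$ depends only on $n$ and $\rho$. Put $\rho_i=0.9\,\rho\,(1-i/(2N))$ and $\mu=\rho/(8N)$.

After round $i$ we will have a piecewise isometry on the union of the balls of radius $\rho_i$ about the centers of the first $i$ colors. It will be within $\eps_i$ of $\Theta$, and of complexity at most $C_i$ in the ball $B_5$ about any center. To carry out round $i$, shrink the old balls to radius $\rho_i$. Then apply the Local Lemma at each center of color $i$, with $K$ the part of the shrunken domain in $B_2$. These changes do not interfere with each other.

Take $\eps_N=1$, and choose $\eps_{N-1},\eps_{N-2},\dots$ in turn from the Local Lemma. Choose $\eps_*$ much smaller than all of them. Then choose $C_1,\dots,C_N$ in turn, and finally $s_*$. All these numbers depend only on $n$ and $\lambda$.

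After round $N$ the domain is a neighborhood of the compact set. The map is within $O(h)$ of $\Theta$. In the coordinates at a nearby center, each piece has an orthogonal matrix whose upper left $n\times n$ block is $I+O(s^2)$. Such a matrix is within $O(s)$ of ${\rm diag}(I,\pm1)$. This is the required bound on the derivative.
\end{proof}

\section{Proofs of the Other Three Lemmas}\label{rest}

\subsection{Proof of the Filling Lemma}

Let $p_0,\dots,p_k$ be the vertices of $B$, also regarded as points of $\R^{n+1}$, and let $\lambda_j(x)$ be the barycentric coordinates. Treat $(\lambda_0,\dots,\lambda_k,c)$ as homogeneous coordinates, and extend all maps homogeneously. We normalize so that $|c|=d$. A point is then given by the direction of $c$ and the numbers $\mu_j=d\lambda_j/r$. Put
$$m_i=\mu_i+\dots+\mu_k,\qquad t_i=1+i\alpha,\qquad D_i=\{\mu_j\geq-2\alpha\mbox{ for }j\geq i,\ \ m_i\leq t_i+\alpha/4\}.$$
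In $D_0$ we also require $m_0\geq1-\alpha/4$. We fix $\alpha>0$ so small that $D_0$ lies in the domain of $G$. The set $D_{k+1}$ is everything.

The map $E$ sends $\{m_i=t_i\}$ into the hyperplane on which the last coordinate equals $\beta d(\lambda_i+\dots+\lambda_k)/t_i$. Let $R_i$ be the reflection in this hyperplane. It fixes $p_0,\dots,p_{i-1}$, and it is within $O(d)$ of the reflection in the last coordinate. Put $T_i=R_0R_1\cdots R_{i-1}$ and $b_i=T_{i+1}p_i$. Then $b_j=T_ip_j$ whenever $j<i$.

Each piece $A$ extends to an affine isometry of the span of its $n$-simplex, so $A(p_j)$ makes sense. We construct piecewise isometries $G_i$ on $D_i$, with $G_0=G$, such that:
\begin{enumerate}
\item[(a)] Every piece has $A(p_j)=b_j$ for $j<i$. Thus $G_i$ is linear in $\mu_0,\dots,\mu_{i-1}$.
\item[(b)] As $\eps_1\to0$, we have $G_i\to T_iE$ uniformly, and $A(p_j)\to T_ip_j$ for all $j$, uniformly over the pieces.
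\end{enumerate}
For $i=0$, (b) holds because $A(p_j)=G(x,c)-r\,\partial_rG+\partial_xG\,(p_j-x)$.

Given $G_i$, consider $\psi(X)=|G_i(X)-b_i|^2-|X-p_i|^2$. On a piece $A$ this function is affine, and it vanishes where $A(X)$ lies on the bisector of $A(p_i)$ and $b_i$. Its homogeneous extension has $\mu_i$-derivative $|A(p_i)-b_i|^2$, which is positive by (b). With $T_iE$ in place of $G_i$, the sign of $\psi$ is that of $m_i-t_i$.

Take a line in the $\mu_i$-direction through a point of $D_{i+1}$. Its segment $|m_i-t_i|\leq\alpha/4$ lies in $D_i$, since on this segment $\mu_i\geq-3\alpha/2$. For small $\eps_1$, the function $\psi$ has exactly one zero on the segment, and it lies in the interior. Call these zeros the $i$-th front. Let $G_{i+1}$ agree with $G_i$ on this front and have $\mu_i$-derivative $b_i$. Its pieces are the maps $RA$, where $R$ is the reflection exchanging $A(p_i)$ and $b_i$. For $j<i$ we have
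$$|b_j-A(p_i)|=|p_j-p_i|=|b_j-b_i|,$$
so $R$ fixes $b_j$. This gives (a). Since $R\to T_iR_iT_i^{-1}$, we get (b).

Over $B$ all the $\mu_j$ are nonnegative, so $m_i\geq m_{i+1}$. As $t_{i+1}-\alpha/4>t_i+\alpha/4$, the fronts are nested there. Let $G'$ be $G$ up to front $0$, then $G_1$ up to front $1$, and so on, ending with $G_{k+1}$. The last region contains all points with $x\in\inte B$ and $r$ small. There $G_{k+1}$ is the sum of $T_{k+1}x$ and a homogeneous function of $c$, so it extends continuously to $r=0$. Items 1 and 3 hold by construction. Item 2 follows from (b), since no $R_i$ changes the middle component. \qed

\subsection{Loops}\label{loops}

We use the fundamental lemma of convex integration, in the form given in [{\bf MDN}, Proposition 3.1].

\begin{lemma}[Loop]
Let $\Omega\subset\R^n\times\R^{n+1}$ be open, with fibers $\Omega_x$. Let $v_0,v_1:\R^n\to\R^{n+1}$ be smooth and equal near a compact set $X$. Suppose that $v_1(x)\in\Omega_x$, and that $v_0(x)$ lies in the convex hull of the component of $\Omega_x$ containing $v_1(x)$. Then there is a smooth family of loops $\ell^t_x:\R/\mathbb Z\to\Omega_x$ such that $\ell^1_x$ has average $v_0(x)$, and $\ell^t_x$ is the constant $v_1(x)$ when $t=0$ or $x$ is near $X$.
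\end{lemma}

Given such loops in a chart and a large number $\nu$, we {\it corrugate\/} a map $f$ in the direction $x_j$ by adding
$$\frac1\nu\int_0^{\nu x_j}\big(\ell^1_x(u)-v_0(x)\big)\,du .$$
This moves $f$ by $O(1/\nu)$, and it changes $df$ by $(\ell^1_x(\nu x_j)-v_0)\,dx_j+O(1/\nu)$.

\subsection{Proof of the Corrugation Lemma}

Put $D=\gamma-f^*e'$. Take a fine cover of $M$ of multiplicity $n+1$, and diagonalize $D$ at one point of each chart. With a partition of unity this approximates $(1-\delta/2)D$, as closely as we like, by a sum of terms $a^2dx_j^2$. Each $a$ is smooth and supported in a chart, and each point lies in at most $n(n+1)$ of the supports. For the last assertion of the lemma, multiply every $a$ by a cutoff which vanishes near the closed set and equals $1$ outside the open set where $(1-\delta)\gamma<f^*e'$.

We add the terms one at a time. Let $f$ now denote the current map, and measure lengths with $e'$. Let $\xi$ be the vector with $dx_j(\xi)=1$ that is $f^*e'$-orthogonal to $\ker dx_j$, and put $v_0=df\,\xi$. In the $2$-plane orthogonal to $df(\ker dx_j)$, consider the circle $|v|^2=|v_0|^2+a^2$. Replacing $v_0$ by a point $v$ of this circle adds $a^2dx_j^2$ to the metric. It turns $\det(df,L)$ into a linear function $\iota(v)$. We have $\iota(v_0)\geq\mu\|\iota\|\,|v_0|$, where $\mu\in(0,1]$ depends only on $n$ and on the current lower bound for $\det(df,L)/{\rm vol}_\gamma$.

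Let $v_1$ be the point of the circle in the direction of $v_0$. There is an arc through $v_1$ whose chord contains $v_0$, and on which
$$\iota(v)\geq\iota(v_0)/2,\qquad |v-v_0|\leq 9a/\mu .$$
If $a\leq\mu|v_0|/4$, take the chord perpendicular to $v_0$; then $|v-v_0|\leq2a$ on the arc. Otherwise take the arc $\iota\geq\iota(v_0)$; then $|v-v_0|\leq2|v_0|+a$.

Let $\Omega_x$ be the set of $v$ within $\delta'$ of the circle with $\iota(v)>\iota(v_0)/3$ and $|v-v_0|<9a/\mu+\delta'$. Apply the Loop Lemma, with $X$ a shell in the chart surrounding the support of $a$, and corrugate inside the shell. Up to errors which vanish as $\delta'\to0$ and $\nu\to\infty$, the metric grows by $a^2dx_j^2$, the determinant shrinks by a factor of at most $3$, and $df$ changes by at most $(9a/\mu)|dx_j|$.

At each point at most $n(n+1)$ steps have more than a vanishingly small effect. So we may take $c_n=4^{-n(n+1)}$, and $\mu$ stays bounded below in terms of $n$ and $J$. The Cauchy--Schwarz inequality bounds the total change in $df\,v$ by a constant times $D(v)^{1/2}$. \qed

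\subsection{Proof of the Immersion Lemma}

Injective bundle maps $TM\to\R^{n+1}$ exist, and any two are homotopic over a contractible set. So there is one, $A$, which equals $d\pi$ near $X$. We change $\pi$ and $A$, away from $X$, until they satisfy $A=d\pi$ everywhere.

Cover $M$ by $n+1$ families of disjoint small charts in which $\gamma$ is very nearly Euclidean. Choose compact subsets of the charts which still cover $M$. We treat the charts in turn. Within a chart we keep the Euclidean norm of $d\pi$ below a bound just above its initial supremum. The $\gamma$-norm of $d\pi$ then grows, in total, by a factor as near $1$ as we like. So the inequality $\pi^*e<\gamma$ survives.

Let $X'$ be the compact subset of the current chart, and let $X$ now include the subsets already treated. Suppose that $A\partial_l=\partial_l\pi$ near $X'$ for $l<j$. Let $\mathcal C_x$ be the open convex set of vectors which can replace the $j$-th column of $d\pi$ without breaking the bound. It contains $v_0=\partial_j\pi$ and $0$. Let $\Omega_x$ be $\mathcal C_x$ minus the span of the $A\partial_l$ with $l\neq j$. This span has codimension two, so $\Omega_x$ is connected and has convex hull $\mathcal C_x$. Let $v_1\in\Omega_x$ be $A\partial_j$ times a smooth positive factor. We take the factor to be at most $1$, equal to $1$ near $X$, and small outside the region where $A=d\pi$.

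The Loop Lemma gives loops $\ell^t_x$. Outside a neighborhood of $X'$, shrink $\ell^1_x$ linearly to the constant loop $v_0$; this stays in $\mathcal C_x$. Corrugate $\pi$ with these loops. Replace $A\partial_j$ by $\ell^t_x(\nu x_j)$, where $t$ drops from $1$ near $X'$ to $0$ farther out. Still farther out, rescale $v_1$ back to $A\partial_j$. The new $A$ is injective, and nothing has changed near $X$. Near $X'$ the first $j$ columns of $A$ and $d\pi$ agree up to $O(1/\nu)$, so a small change in $A$ makes them equal. After $n$ such steps $A=d\pi$ near $X\cup X'$. When all the charts are done, $\pi$ is the required immersion. \qed

\section{Discussion}

The proof is an existence proof. It uses compactness at several points, and it gives no bound on the number of pieces. For flat $2$-tori, $8$ vertices always suffice [{\bf DLST}]. It is natural to ask whether, in higher dimensions, the number of vertices can be bounded in terms of the triangulation alone, independently of the edge lengths.

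We have treated closed orientable manifolds in codimension one. The method gives more than the statement of Theorem \ref{two}: the approximating hypersurface is a graph over the original one in its tubular neighborhood. We have not treated the approximation of short embeddings of arbitrary polyhedra, where several sheets may meet along a face and no transverse vector field need exist.

\section{References}

\setlength{\parskip}{0.5\baselineskip}
\setlength{\parindent}{0pt}

[{\bf A}] A. Akopyan, {\it PL-analogue of Nash--Kuiper theorem\/} (in Russian), preprint (2007)

[{\bf Br}] U. Brehm, {\it Extensions of distance reducing mappings to piecewise congruent mappings on $\R^m$\/}, J. Geom. {\bf 16} (1981) 187--193

[{\bf BZ1}] Yu. D. Burago and V. A. Zalgaller, {\it Polyhedral realizations of developments\/} (in Russian), Vestnik Leningrad Univ. {\bf 15} (1960) 66--80

[{\bf BZ2}] Yu. D. Burago and V. A. Zalgaller, {\it Isometric piecewise-linear embeddings of two-dimensional manifolds with a polyhedral metric into $\R^3$\/}, Algebra i Analiz {\bf 7}:3 (1995) 76--95; St. Petersburg Math. J. {\bf 7} (1996) 369--385

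[{\bf DLST}] P. Doyle, F. Lander, R. E. Schwartz and S. Trettel, {\it A universal $8$-vertex origami torus triangulation\/}, arXiv 2611.21909 (2026)

[{\bf G}] M. Gromov, {\it Partial Differential Relations\/}, Springer (1986)

[{\bf Kr}] S. Krat, {\it Approximation problems in length geometry\/}, Ph.D. thesis, Pennsylvania State University (2004)

[{\bf Ku}] N. H. Kuiper, {\it On $C^1$-isometric imbeddings I, II\/}, Indag. Math. {\bf 17} (1955) 545--556, 683--689

[{\bf LT}] F. Lazarus and F. Tallerie, {\it A universal triangulation for flat tori\/}, arXiv 2203.05496

[{\bf M}] B. Minemyer, {\it Isometric embeddings of polyhedra into Euclidean space\/}, J. Topol. Anal. {\bf 7} (2015); arXiv 1211.0586

[{\bf MDN}] P. Massot, F. van Doorn and O. Nash, {\it Formalising the $h$-principle and sphere eversion\/}, Proceedings of CPP 2023; arXiv 2210.07746

[{\bf Mi}] G. J. Minty, {\it Monotone (nonlinear) operators in Hilbert space\/}, Duke Math. J. {\bf 29} (1962) 341--346

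[{\bf N}] J. Nash, {\it $C^1$ isometric imbeddings\/}, Ann. of Math. {\bf 60} (1954) 383--396

[{\bf Sa}] E. Saucan, {\it On a construction of Burago and Zalgaller\/}, Asian J. Math. {\bf 16} (2012) 587--606

[{\bf Sc}] R. E. Schwartz, {\it Vertex-minimal paper tori\/}, arXiv 2507.14998 (2025)

[{\bf W}] J. H. C. Whitehead, {\it On $C^1$-complexes\/}, Ann. of Math. {\bf 41} (1940) 809--824

[{\bf Z}] V. A. Zalgaller, {\it Isometric imbedding of polyhedra\/} (in Russian), Dokl. Akad. Nauk SSSR {\bf 123} (1958) 599--601

\end{document}
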